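# Tight Lower Bounds for Approximate Equilibria in Anonymous Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $\epsilon$-approximate Nash equilibrium of an anonymous game with $n$ players and a fixed number $s$ of strategies can be found in time $\mathrm{poly}(n)\exp(O(\log^s(1/\epsilon)))$. We show that, under the Exponential Time Hypothesis for PPAD, the exponent $s$ is optimal for every $s\ge 2$, already at $\epsilon=1/n$. In particular, the PTAS of Daskalakis and Papadimitriou for two strategies cannot be improved to an FPTAS.

## 1 Introduction

Should you drive tomorrow, or take the train? You care how crowded each will be, but not who is in the crowd, and every other commuter weighs the same numbers in her own way. This is an *anonymous game* with two strategies. In this paper we determine how the time needed to find an equilibrium of such a game grows with the accuracy required.

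Daskalakis and Papadimitriou [DP07] gave a PTAS for two strategies, with running time $n^{O(1/\epsilon^2)}$, and then extended it to any fixed number $s$ of strategies [DP08]. A series of improvements [Das08, DP09, DDKT16] led to the bound $\mathrm{poly}(n)\exp(O(\log^s(1/\epsilon)))$ of Diakonikolas, Kane and Stewart [DKS16a, DKS16b], which holds even for well-supported equilibria. Cheng, Diakonikolas and Stewart [CDS17] reached error $n^{-1+a}$ in polynomial time for every fixed $a>0$, and conjectured that some inverse polynomial error requires quasi-polynomial time.

How much of this is necessary? For exponentially small error the problem is PPAD-complete [CDO15], even with two strategies [Liu26]. For inverse polynomial error there are two recent lower bounds, both under the Exponential Time Hypothesis (ETH) for PPAD. Liu [Liu26] showed that three strategies require time $\exp(\log^{2-o(1)}n)$ at error $1/n$. Cheng [Che26] showed that $s\ge4$ strategies require time $\exp(\log^{s-2-o(1)}n)$ at error $n^{-1-a}$. These results leave a gap in the exponent for every $s$, and they do not exclude an FPTAS for two strategies.

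*We close the gap for every $s\geq2$: under ETH for PPAD, finding a $1/n$-approximate equilibrium requires time $\exp(\log^s n/(\log\log n)^{O(1)})$* (Corollary 3.2). This matches the known algorithms up to a power of $\log\log n$ in the exponent. The reduction itself is unconditional. It turns an END-OF-LINE instance of size $N$ into a game with $2^{\tilde O(N^{1/s})}$ players.

Like [Liu26, Che26], we read information from the generating function of the strategy counts by interpolation. The division by a known product and the tensor grids are as in [Che26], and the odds coordinates are as in [Liu26]. Two things are new. First, we control the players' mixed strategies without reserving any strategy for the purpose. Second, each variable we encode carries about $\log n$ bits rather than a constant number.

### 1.1 Definitions and Notation

An *anonymous game* has $n$ players and strategies $0,1,\dots,d$, where $d=s-1\ge1$ is fixed. The utility of a player for a strategy is a function, given as a table with values in $[0,1]$, of the numbers of other players choosing each strategy. The *regret* of a player in a mixed profile is the most she can gain by deviating. An *$\epsilon$-equilibrium* is a profile with all regrets at most $\epsilon$. It is *well-supported* if every strategy in use is within $\epsilon$ of a best response.

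An instance of END-OF-LINE consists of Boolean circuits $S,P$ of total size $N$ with $P(0)=0\ne S(0)$. A solution is a string $v$ with $P(S(v))\ne v$ or $S(P(v))\neq v\ne0$. *ETH for PPAD* [BPR16, Rub16] states that, for some constant $C$, this problem cannot be solved in time $2^{N/\log^CN}$.

The symbol $\tilde O$ hides powers of $\log N$. We write $t_+=\max(t,0)$, and $\mathrm{sat}(t)$ for the point of $[-1,1]$ nearest to $t$. For variables $z=(z_1,\dots,z_d)$ and $r\in\mathbb R^d$, we put $A_r=1+\langle r,z\rangle$.

## 2 Fixed Points in Few Variables

**Definition 2.1.** A *network* with $M$ variables and *steepness* $H$ consists of affine forms $\lambda_1,\dots,\lambda_M$ on $\mathbb R^M$ and $H$-Lipschitz functions $f_1,\dots,f_M:\mathbb R\to[-1,1]$. The absolute values of the coefficients of each form sum to at most $H$. Each $f_j$ is computable in time polynomial in $H$, $M$ and the number of bits involved. A *solution* is a vector $y$ with $|y_j-f_j(\lambda_j(y))|\le 1/10$ for all $j$.

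In this section we prove the following.

**Theorem 2.2.** *Let $L$ be a power of two with $\log_2N\le L\le N$. END-OF-LINE reduces, in time $2^{\tilde O(L)}$, to solving a network with $\tilde O(N/L)$ variables and steepness $2^{\tilde O(L)}$.*

We first pack bits into words. A *word gate* is an arbitrary function from two $L$-bit words to one. The next lemma is proved in the appendix.

**Lemma 2.3.** *We may assume that $S$ and $P$ act on $\mathcal V=\{0,\dots,2^L-1\}^q$ with $q=\tilde O(N/L)$, and are computed by circuits of $\tilde O(N/L)$ word gates and depth $\tilde O(1)$.*

In a *real circuit*, each gate applies a function $\phi$ to an affine form in the inputs and earlier gates. The supremum of $|\phi|$, its Lipschitz constant and the coefficient sum of the form are all $2^{O(L)}$. Such circuits compute maxima and, through squares, products of numbers of size $2^{O(L)}$. They also evaluate a word gate on integers $a,b$, by applying a piecewise linear interpolation of its table to $2^La+b$.

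The following embedding of paths is in the spirit of [HPV89, Rub16]. Let $R=2^{L+1}$, and use the maximum norm.

**Lemma 2.4.** *There are an absolute constant $\kappa\in(0,1)$ and a map $\Phi(x,x',\zeta)$ from $[-2R,2R]^{q+q+2}$ to $\mathbb R^{2q+2}$, computed by a real circuit with $\tilde O(N/L)$ gates and depth $\tilde O(1)$, such that:*

1. *If a coordinate of the argument has absolute value at least $0.9R$, the same coordinate of $\Phi$ has the opposite sign and absolute value at least $1$.*
2. *If $\|\Phi(x,x',\zeta)\|\le\kappa$, then $x$ or $x'$ is within $0.3$ of a solution.*

**Proof:** Write $X=(x,x')$ and regard $\zeta$ as a complex number. Let $\mathrm{rd}$ be a piecewise linear map into $[0,2^L-1]^q$ that rounds correctly within distance $1/3$ of $\mathcal V$. Put $w=\mathrm{rd}(x')$ and $v=\mathrm{rd}(x)$. The circuits for $S(w)$ and $P(v)$ always output points of $[0,2^L-1]^q$, and they are correct on $\mathcal V$.

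Let $t$ be $1$ for $\mathrm{Re}\,\zeta\le0.6$, be $0$ for $\mathrm{Re}\,\zeta\ge0.8$, and be linear in between. Set
$$\gamma_1=((1-t)w+tS(w),\,w),\qquad \rho_1=\max(\|X-\gamma_1\|,\ \mathrm{dist}(x',\mathcal V)),$$
$$\gamma_2=(v,\,(1-t)v+tP(v)),\qquad \rho_2=\max(\|X-\gamma_2\|,\ \mathrm{dist}(x,\mathcal V)).$$

We use the following cutoffs with values in $[0,1]$. The piecewise linear function $\omega$ falls from $1$ to $0$ on $[0.2,0.3]$, and $\omega'$ does so on $[0.1,0.2]$. The functions $\chi_1,\chi_2$ vanish for $|\zeta|\le0.9$, have sum at most $1$, and have sum exactly $1$ for $|\zeta|\ge1$. Moreover $\chi_1=0$ for $\mathrm{Im}\,\zeta\le-0.1$, and $\chi_2=0$ for $\mathrm{Im}\,\zeta\ge0.1$. They can be taken to be products of piecewise linear functions of $|\zeta|^2$ and $\mathrm{Im}\,\zeta$.

Let $W(\zeta)=\zeta-\zeta e^{2\pi i|\zeta|}$ for $1\le|\zeta|\le2$, and $W=0$ elsewhere. Thus $|-\zeta+W|=|\zeta|$. Consider $-\zeta+\chi_2W$ on the boundary of $\Omega=\{|\zeta|\le3,\ \mathrm{Re}\,\zeta\le1/2\}$. It equals $-\zeta$, except that it makes one extra clockwise turn on the lower half of the chord. Its winding number is therefore zero. Hence there is a continuous $W_0$, vanishing outside $\Omega$, such that $-\zeta+\chi_2W+W_0$ has no zero in $\Omega$. Define
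$$\Phi_X=-X+\sum_k\chi_k\,\omega(\rho_k)\gamma_k,\qquad \Phi_\zeta=-\zeta+\sum_k\chi_k\,\omega'(\rho_k)W+\omega'(\|X\|)W_0 .$$
Property 1 is immediate for large $L$. For property 2, suppose that $\|\Phi\|\le2\kappa$ and that neither $x$ nor $x'$ is within $0.3$ of a solution.

*Case 1: $\|X\|<0.3$ and $\mathrm{Re}\,\zeta\le0.6$.* Here $v=w=0$, $\gamma_2=0$ and $\rho_1\ge0.7$. So $\Phi_X=-X$, whence $\|X\|\le2\kappa$ and $\Phi_\zeta=-\zeta+\chi_2W+W_0$. On $\Omega$ this is bounded away from zero. At the remaining points of this case it has modulus $|\zeta|\ge1/2$. For small $\kappa$ we have a contradiction.

*Case 2: all other points.* The $W_0$ term vanishes. Suppose that $\chi_k\omega'(\rho_k)W\ne0$ for some $k$, so that $\rho_k<0.2$ and $\chi_1+\chi_2=1$.

If both $\chi_1$ and $\chi_2$ are positive, then $t\in\{0,1\}$. For $t=0$ we get $v=w$. For $t=1$ we get $v=S(w)$ and $w=P(v)$: one equation follows from $\rho_k<0.2$, and the other holds because we are neither near a solution nor in Case 1. In both events $\gamma_1=\gamma_2$ and $\rho_1=\rho_2$.

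Thus $\Phi_X=\gamma_k-X$, whether or not both cutoffs are positive. So $\rho_k\le2\kappa$ and $|\Phi_\zeta|=|\zeta|\ge1$, a contradiction. We conclude that $\Phi_\zeta=-\zeta$. Then $\chi_1=\chi_2=0$ and $\Phi_X=-X$, which puts us in Case 1.

Finally, replace $W$ and $W_0$ by uniform $\kappa/4$-approximations that are fixed rational polynomials in the projection of $\zeta$ onto $[-3,3]^2$. The resulting map has the required circuit. ∎

A network enforces its equations only to within $1/10$. We recover precision by voting among shifted samples, a variant of the averaging device of [DGP09].

**Lemma 2.5.** *Let $\phi:\mathbb R\to[-1/2,1/2]$ be $H_0$-Lipschitz, let $\lambda$ be an affine form with coefficient sum at most $H_0$, and let $0<\Delta\le1/100$. Seven network variables of steepness $O(H_0+\Delta^{-2})$ suffice to force one of them, $w$, to satisfy $|w-\phi(\lambda)|\le(2H_0+5)\Delta$.*

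**Proof:** Let $f$ have period $\Delta$, rising linearly from $-1$ to $1$ on $[-\Delta^2,\Delta^2]$ and falling linearly back on $[\Delta^2,\Delta-\Delta^2]$. For integers $a$ and $|\theta|\le\Delta/3$, let
$$g(a\Delta+\theta)=\mathrm{sat}\big((\phi(a\Delta)-4\theta/\Delta)/\Delta\big),$$
and interpolate linearly in the gaps. For $k=0,1,2$ put $t_k=\lambda-k\Delta/3-\Delta a_k/2$. The seven equations are
$$a_k\approx f(t_k),\qquad b_k\approx g(t_k+\Delta w/4),\qquad w\approx\mathrm{sat}(2(b_0+b_1+b_2)).$$

Call $k$ *bad* if $t_k$ is farther than $\Delta^2$ from $\Delta\mathbb Z$. Substituting the falling branch of $f$ shows that $\lambda-k\Delta/3$ is then within $\Delta/10$ of $\Delta(\mathbb Z+1/2)$. So at most one $k$ is bad. For the others, the grid point nearest to $t_k$ is within $2\Delta$ of $\lambda$.

If $w<\phi(\lambda)-(2H_0+5)\Delta$, then two of the $b_k$ are at least $0.9$ and the third is at least $-1.1$. Hence $w\ge0.9$, a contradiction. The other direction is symmetric. ∎

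**Proof of Theorem 2.2:** Represent each input of $\Phi$ as $Ry$, with $y$ a network variable. Scale the gate values down by $2^{O(L)}$ and apply Lemma 2.5 to every gate. Errors grow by a factor $2^{O(L)}$ per layer, so some $\Delta=2^{-\tilde O(L)}$ gives outputs $\tilde\Phi$ within $\kappa/2$ of $\Phi$.

Give each input variable the equation $y\approx\mathrm{sat}(2\tilde\Phi/\kappa)$, using its own coordinate of $\tilde\Phi$. If that coordinate is at least $\kappa/2$ in absolute value, then $y$ has the same sign and $|y|\ge0.9$, contradicting property 1. So $\|\Phi\|\le\kappa$, and rounding $x$ or $x'$ gives a solution. ∎

## 3 Approximate Mixed Nash Equilibria

### 3.1 The Lower Bound

**Theorem 3.1.** *Fix $s=d+1\ge2$. For a network with at most $m^d$ variables and steepness at most $2^m$, there is $n_0=2^{O(m\log m)}$ with the following property. For every $n\ge n_0$, one can construct in time $\mathrm{poly}(n)$ an anonymous game with $n$ players and $s$ strategies, such that a solution of the network can be computed in polynomial time from any $1/n$-equilibrium, and from any well-supported $1/n_0$-equilibrium.*

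Our main result follows from this.

**Corollary 3.2.** *Fix $s\ge2$.*

1. *If $1/n$-equilibria of $s$-strategy anonymous games can be found in time $\exp(O(\log^\gamma n))$, where $\gamma\ge1$, then END-OF-LINE can be solved in time $2^{\tilde O(N^{\gamma/s})}$. In particular, an FPTAS for two strategies would solve it in time $2^{\tilde O(\sqrt N)}$.*
2. *Under ETH for PPAD, there is a constant $C$ such that no algorithm finds $1/n$-equilibria in time $\exp(\log^sn/(\log\log n)^C)$. The same holds for well-supported $n^{-a}$-equilibria, for every fixed $a>0$.*

**Proof:** Apply Theorem 2.2 with $L=\Theta(N^{1/s})$. The network satisfies the hypothesis of Theorem 3.1 for some $m=\tilde O(N^{1/s})$. Take $n=n_0$, or $n=\max(n_0,\lceil n_0^{1/a}\rceil)$ for the last assertion. Then $\log n=\tilde O(N^{1/s})$, and we may take $n$ large enough that $\log n\ge N^{1/s}$. Both parts follow. ∎

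**Proof Technique:** At inverse polynomial accuracy, only about $\log^dn$ moments of the profile are visible. We let each of them carry about $\log n$ bits. The function $f_j$ is tabulated by a large population of *lookup players*, one for each value $t$ of its argument $x_j$. Only those with $t$ very near $x_j$ randomize, and together they report $f_j(x_j)$.

For this, a lookup player must observe $(x_j-t)^2$ very precisely, although her utility is linear in the distribution of the counts. Two further groups make this possible. *Writers* copy the $x_j$ into high-degree coefficients of the generating function. *Squarers* move in opposite pairs, so that only their second-order effect survives. The remaining players multiply every observation by an unknown factor close to $1$. We arrange that this factor multiplies $(x_j-t)^2$ as a whole, where it is harmless.

### 3.2 Giving Instructions to the Players

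We first show how to make a player's odds equal to a prescribed linear function of what she observes. An *instruction* is a tuple $\ell_i=(\ell_{i1},\dots,\ell_{id})$ of linear functionals on $\mathbb R[z]$.

**Lemma 3.3.** *Let $B$ be a large integer. Suppose we are given at most $B$* workers*, each labelled* firm *or* soft*, and each with an instruction whose values on monomials are at most $B$ in absolute value. For every $n\ge B^{90}$ there is an $n$-player anonymous game, consisting of the workers, $d$* absorbers*, $2dB$* regulators *and* idle *players, with the following property.*

*From any $1/n$-equilibrium or well-supported $B^{-90}$-equilibrium, one can compute in polynomial time vectors $r_i\in\mathbb R^d_{\ge0}$ for all players except the regulators. Put $Q_i=\prod_{k\ne i}A_{r_k}$, and say that worker $i$* obeys *in coordinate $l$ if $|r_{il}-\ell_{il}(Q_i)_+|\le1/B$. Then, for every $l\in[d]$:*

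- *(a) $|\sum_ir_{il}-3|\le1/B$. Idle players have $\|r_i\|_1\le2/n$, and the vector of absorber $l$ is a multiple of $e_l$.*
- *(b) Every worker has $r_{il}\le\ell_{il}(Q_i)_++1/B$.*
- *(c) Either all firm workers obey in coordinate $l$, or $r_{il}=0$ for all soft workers and for absorber $l$.*
- *(d) If absorber $l$ has a nonzero vector, all workers obey in coordinate $l$.*

**Proof:** There are $2B$ regulators of each type $l\in[d]$. Let $T_l$ be the number of players choosing $l$ minus the number of regulators of type $l$. Let $T^i$ be the same vector computed without player $i$. It is a function of the counts that $i$ observes.

Put $\alpha=B^{-2}$ and $\theta=B^{-20}$. Let $\gamma_i$ be $B^{-22}$ for firm workers, $B^{-26}$ for soft workers, and $0$ for absorbers. The utilities are as follows.

- A worker gets $0$ from strategy $0$. From strategy $l$ she gets
$$\theta\,\mathbf 1[T^i_l=0]-\mathbf 1[T^i_l<0]+\gamma_i\Big(\ell_{il}(z^{T^i})\mathbf 1[T^i\ge0]+\mathbf 1[T^i=e_l]-3\cdot\mathbf 1[T^i=0]\Big).$$
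- Absorber $l$ has the same utilities for strategies $0$ and $l$, and gets $-5$ from the others.
- A regulator of type $l$ gets $0$ from strategy $l$. She gets $\mathbf 1[T^i\le e_l]-4\cdot\mathbf 1[T^i\le0]+\alpha$ from strategy $0$, and $-5$ from the others.

These utilities are mapped affinely from $[-5,5]$ to $[0,1]$ and approximated by multiples of $1/n$. An idle player gets $1$ from strategy $0$ and $0$ otherwise, so she leaves strategy $0$ with probability at most $1/n$. Hence all idle players choose $0$ with probability at least $1/4$.

As in [CDO15], we first clean the profile. For each non-idle player, move to a best response the probability of all strategies more than $B^{-45}$ below it. This changes expected utilities by $O(B^{-44})$. Afterwards these players use only $\epsilon_0$-best responses, in the original scale, with $\epsilon_0=B^{-40}$.

Let $p_{il}$ denote the resulting probabilities. Call workers and absorbers *active*, and call $l$ *live* if some active player has $p_{il}>0$. Let $\mu_l$ be the expected number of regulators of type $l$ who choose $0$.

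*Step 1: $\Pr[T\le0]\ge\alpha/4$.* If every regulator surely chose $0$, each would see $T^i\le0$ with probability at least $0.99$, by Markov's inequality for the idle players. She would then strictly prefer her own type's strategy. So some regulator uses that strategy, which gives $3\Pr[T^i\le0]\ge\alpha-\epsilon_0$. Finally, $T\le T^i$ for a regulator.

*Step 2: $\mu_l=O(B^{-18})$ for live $l$.* An active player with $p_{il}>0$ has $\Pr[T^i_l<0]\le2\theta$. Hence $\Pr[T_l<0]\le2\theta$ and $\Pr[T_l=0]\ge\alpha/5$. Also $\alpha/4\le\Pr[T_l\le0]\le1-p_{il}+2\theta$. So the sum of $p_{il}/(1-p_{il})$ over all non-regulators is $O(B^3)$.

Write $T_l=U-Y$, where $U$ counts the non-regulators choosing $l$, and $Y$ counts the regulators of type $l$ choosing $0$. The bound on the odds gives $\Pr[U=k]\le O(B^3)\Pr[U=k-1]$ for $k\geq1$. Therefore
$$\Pr[T_l=0,\ Y\ge1]\le O(B^3)\Pr[T_l=-1]=O(B^3\theta),$$
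and so $\Pr[U=0]\ge\alpha/6$. Since $\Pr[U=0]\Pr[Y\ge1]\le2\theta$, the claim follows.

*Step 3: with probability $\Omega(1)$, all active players choose $0$.* Call this probability $\Pi'$. Active players use only $0$ and live strategies. So Step 2 bounds $\Pr[T\le0]$, and $\Pr[T^i\le0]$ for each regulator, by $\Pi'+O(B^{-18})$. In particular $\Pi'\ge\alpha/5$, and we may define $r_{il}=p_{il}/p_{i0}$ for every non-regulator.

For live $l$, a regulator of type $l$ uses strategy $l$. Thus $\Pr[E_l]\le3\Pr[T^i\le0]$, where $E_l$ is the event that $T^i\le e_l$ and $T_l^i=1$. On the other hand,
$$\Pr[E_l]\ge\tfrac14\big(1-O(B^{-18})\big)\,\Pi'\sum_{k\text{ active}}r_{kl}.$$
So this sum is at most $13$, and $\Pi'\ge e^{-13d}$.

*Step 4: every $l$ is live, and (a) holds.* Absorber $l$ uses strategy $0$, so for her $\theta\Pr[T^i_l=0]\le\Pr[T^i_l<0]+\epsilon_0$. By Step 3 this forces $\mu_l>0$. Take a regulator $i$ of type $l$ who uses strategy $0$. Then
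$$3\Pr[T^i\le0]\le\Pr[E_l]+2\alpha .$$
If $l$ were not live, then on $E_l$ some idle player would choose $l$. Switching her to $0$, and summing over idle players, gives $\Pr[E_l]\le2\Pr[T^i\le0]$. Hence $\Pr[T^i\le0]\le2\alpha$, contradicting Step 3.

So $l$ is live, and by Step 2 this regulator is indifferent up to $\epsilon_0$. Let $\Pi=\Omega(1)$ be the probability that all non-regulators choose $0$. Her indifference reads $\Pi(\sum_kr_{kl}-3)=O(\alpha)$, which proves (a).

*Step 5.* Let $i$ be active. Let $\Pi_i$ be the probability that all other non-regulators choose $0$, and $\Pi_{il}$ the probability that none of them chooses $l$. Both are $\Omega(1)$. The counts of these players have generating function $\Pi_iQ_i$. By Step 2 and the estimate $\sum_kr_{kl}=3+O(\alpha)$, the expected utility of $i$ for strategy $l$ is
$$\Pi_{il}(\theta-\mu_l)+\gamma_i\Pi_i\big(\ell_{il}(Q_i)-r_{il}+O(\alpha)\big)+O(B^{-36}).$$
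This is at most $\epsilon_0$, and it is at least $-\epsilon_0$ if $r_{il}>0$.

For absorber $l$ we obtain $\mu_l-\theta\ge-O(B^{-36})$, which gives (b). If her vector is nonzero we obtain $|\mu_l-\theta|=O(B^{-36})$, which gives (d). If $\mu_l-\theta\le B^{-24}$, all firm workers obey. Otherwise the first term dominates for the absorber and for all soft workers, since $\ell_{il}(Q_i)=O(B)$. This gives (c). ∎

### 3.3 Power Series

Let $c$ be a large integer depending only on $d$, and let $m$ be even and large in terms of $c$. Constants in $O(\cdot)$ depend on $d$ but not on $c$. Put
$$\sigma=m^{-c},\qquad \eta=\sigma^{c^2},\qquad b=\sigma^2\eta,\qquad \delta=\sigma^{c^3m/20},$$
$$D_1=cm,\qquad D_2=c^2m,\qquad D=13D_2,\qquad M=m^d .$$
The notation $O^*(\cdot)$ hides a factor $\sigma^{-O(c^2m)}=\delta^{-O(1/c)}$. We choose $c$ so that each such factor below is at most $\delta^{-1/20}$.

Power series in $z$ are truncated to degree less than $D$. The norm $\|F\|$ is the sum of the absolute values of the coefficients, and error terms for series refer to this norm. We write $z=(u,z')$, so that $u=z_1$. Let $z^1,\dots,z^M$ be the points of $\{1/m,2/m,\dots,1\}^d$.

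**Lemma 3.4.** *(i) For any numbers $v_j$ there is a polynomial $V$ of degree at most $dm$, linear in the $v_j$, with $V(z^j)=v_j$ and $\|V\|=O^*(\max_j|v_j|)$.*

*(ii) Let $0<\lambda\le1$ and $k\le D$. For every $F$ there are numbers $\xi_a$, linear in $F$ and indexed by $a\in\frac\lambda k\{1,\dots,k\}^d$, such that $\sum_a\xi_a/A_a$ agrees with $F$ in all degrees below $k$, and $|\xi_a|\le(2k/\lambda)^{O(k)}\|F\|$.*

**Proof:** The coefficient of $z^\beta$ in $1/A_a$ is $(-1)^{|\beta|}\binom{|\beta|}{\beta}a^\beta$. So both parts amount to inverting a tensor power of a Vandermonde matrix, and Lagrange's formula gives the bounds. ∎

For $k\in\{1,2\}$, call $G$ *short at level $k$* if $\|G\|=O^*(1)$ and its terms of degree at least $D_k/2$ have norm $O^*(\delta^{10})$. Note that $\eta^{D_1/2}=\sigma^{cD_2/2}=\delta^{10}$. So it suffices that $\|G(tz)\|=O(1)$ for some $t=\Omega(1/\eta)$ when $k=1$, or for some $t=\Omega(\sigma^{-c})$ when $k=2$.

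For $g\in\{0,1,2,3\}$ define a functional $R^k_{gj}$ as follows. Keep the monomials whose degree in $u$ lies in $[3gD_k,3(g+1)D_k)$ and whose degree in $z'$ is at most $D_k$. Divide by $u^{3gD_k}$ and evaluate at $z^j$. Call a series *invisible at level $k$* if each of its monomials has degree at least $12D_k$ in $u$, or more than $D_k$ in $z'$.

**Lemma 3.5.** *At level $k$, let $G$ be short and let $F=\sum_{g=0}^3u^{3gD_k}V_g+F'$, where $F'$ is invisible and each $V_g$ has norm $O^*(1)$ and degree at most $2D_k$ in $u$. If $V_g$ has degree at most $D_k/2$ in $z'$, then*
$$R^k_{gj}(FG)=V_g(z^j)G(z^j)+O^*(\delta^{10}).$$

**Proof:** The product $F'G$ contributes nothing. Discard the terms of $G$ of degree at least $D_k/2$. The monomials that $R^k_{gj}$ keeps are then exactly those of $u^{3gD_k}V_gG$. ∎

The next lemma lets the second-order effect of the squarers produce an arbitrary signal, although squares have only one sign. Put $\psi_a=u/A_a$ and $\Psi_{aj}=-\psi_a^2-2\psi_a(z^j)\psi_a$. A *boundary series* is a linear combination, with coefficient sum $O^*(1)$, of series $\psi_a$ with $a\in[0,\sigma]^d$ and $a_1\in\{0,\sigma\}$.

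**Lemma 3.6.** *For every $j$ and every $F$ divisible by $u$ with $\|F\|=O^*(1)$, there are $D^d$ points $a\in[\sigma^2,\sigma]^d$ and weights $0\le\omega_a\le O^*(1)$ such that $\sum_a\omega_a\Psi_{aj}-F$ is a boundary series.*

Finally we need a well-conditioned way to observe the lookup players. Let $b_1,\dots,b_M$ be the tensor grid in $[0,b]^d$ formed from the $m$ Chebyshev nodes of $[0,b]$. Their coordinates are at distance at least $b/(4m^2)$ from $0$ and from $b$.

Consider polynomials $h(r)$ of degree at most $dm+3$. Let $|h|$ be the maximum of the absolute value on $[0,b]^d$, and let $h_k$ be the homogeneous part of degree $k$. Define a bilinear pairing by $[1/A_r,h]=h(r)$ for all $r$, and put
$$\|F\|_*=\max_{|h|\le1}[F,h],\qquad \hat h=\sum_{k\ge2}\frac{h_k}k,\qquad I_j(h,t)=\int_{\mathbb R}\hat h\big((t-\tau^2)_+b_j\big)\,d\tau .$$

**Lemma 3.7.** *(i) $\|FG\|_*\le m^{O(1)}\|F\|_*\|G\|_*$.*

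*(ii) $[\log A_r-\langle r,z\rangle,h]=-\hat h(r)$. On $[0,b]^d$, the derivatives of $\hat h$ of order at most three with respect to $r/b$ are at most $m^{O(1)}|h|$.*

*(iii) There are polynomials $h^1,\dots,h^M$, with no terms of degree below three and with $|h^j|\le m^{O(1)}$, such that $\partial_tI_{j'}(h^j,1)=-\mathbf 1[j=j']$. The functionals $[\,\cdot\,,h^j]$ have norm $O^*(1)$.*

Lemmas 3.6 and 3.7 are proved in the appendix.

### 3.4 Proof of Theorem 3.1

Pad the network to $M$ variables. Put $K=\sigma^{-2}$ and $w=2^{-m}\sigma$, and let
$$J_0=\exp\Big(K\sum_j\int_{-1}^1\big(\log A_{(1-\tau^2)b_j}-(1-\tau^2)\langle b_j,z\rangle\big)\,d\tau\Big).$$
Define
$$y_j(F)=\sigma^{-1}[F/J_0,h^j],\qquad x_j(F)=\lambda_j(y(F)).$$
We multiply the constant term of $\lambda_j$ by $F(0)$, so that $x_j$ is linear. These functionals have norm $O^*(1)$. All series observed below have constant term $1$, so instructions may likewise contain constants.

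#### The workers

Each writer and each squarer has a *home* $a_i\in\mathbb R^d_{>0}$, specified below. Put
$$\nu=(3,\dots,3)-\sum_ia_i,\qquad Q_0=e^{\langle\nu,z\rangle}\prod_iA_{a_i}.$$
Let $\tilde Q_i=A_{a_i}Q_i/Q_0$ for writers and squarers, and $\tilde Q_i=Q_i/Q_0$ for lookup players. There will be at most $m^{2d+1}$ homes, all in $[0,\sigma]^d$. So their sum is $o(1)$, and $\|1/Q_0\|=O(1)$.

**Writers** (firm). There is one for each home $a$ in the grid of Lemma 3.4(ii) with $\lambda=\sigma^c$ and $k=13D_1$. Her instruction is $a+\delta\xi_ae_1$. Here the $\xi_a$ represent $u^{3D_1-1}V$, where $V$ interpolates the values $x_j(\tilde Q_i)$.

**Squarers** (firm). For each $j\in[M]$ and $g\in\{1,2,3\}$, apply Lemma 3.6 to $u^{3gD_2}$ times the interpolating polynomial that is $1$ at $z^j$ and $0$ at the other points. Put $\mathcal R_{gj}=\delta^{-1}R^1_{1j}+gR^1_{0j}$. Each resulting point $a$ is the home of two squarers, with instructions
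$$a\pm\delta^3\sqrt{\omega_a}\;\frac{\mathcal R_{gj}(A_a\tilde Q_i)}{A_a(z^j)}\;e_1 .$$

**Lookup players** (soft). There is one for each $j$ and each $t\in(w/K)\mathbb Z$ with $|t|\le\delta^{-1/10}$. Choose numbers $c_g(t)=O(1+t^2)$ such that $(x-t)^2=\sum_{g=1}^3c_g(t)(x+g)^2$ for all $x$. Put $W=(1+\sigma u)^{D_2+1}$. Her instruction is
$$\Big(1+\sigma^3f_j(t)-\sum_{g=1}^3c_g(t)\frac{R^2_{gj}(W\tilde Q_i)}{w^2\delta^6\,W(z^j)}\Big)\,b_j .$$

**Fillers** (firm). There are $\lceil\delta^{-2}\rceil$ for each $l\in[d]$, with instruction $\delta(9-2q_{il}-\pi_l^*)e_l$. Here $q_{il}$ is the coefficient of $z_l^2$ in $Q_i$, and
$$\pi_l^*=\sum_ia_{il}^2+K\sum_jb_{jl}^2\int_{-1}^1(1-\tau^2)^2d\tau+mM\sigma b^2 .$$

Apply Lemma 3.3 with $B=\lceil\delta^{-100}\rceil$, and set $n_0=B^{90}=2^{O(m\log m)}$. All the numbers involved can be computed to the required precision in time $\mathrm{poly}(n)$. Fix an equilibrium and its vectors $r_i$. The errors $1/B$ are absorbed into the error terms below.

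Call lookup players, fillers, absorbers and idle players *small*. Put
$$J=e^{-\langle\nu,z\rangle}\prod_{i\text{ small}}A_{r_i},\qquad Z_1=\prod_{i\text{ writer}}\frac{A_{r_i}}{A_{a_i}},\qquad Z_2=\prod_{i\text{ squarer}}\frac{A_{r_i}}{A_{a_i}}.$$
We shall prove that $y(J)$ solves the network. Write $x_j=x_j(J)$ and $\phi_j=f_j(x_j)$.

#### Bounding the small players

By (a), $\|Q_i\|=O(1)$. So the instructions of writers are within $O^*(\delta)$ of their homes, and those of squarers are within $O^*(\delta^2)$. By (b), fillers have $\|r_i\|_1=O(\delta)$. Therefore fillers and idle players together contribute $O(\delta)$ to $\pi_l:=\sum_ir_{il}^2$.

The instruction of a filler for coordinate $l$ equals $\delta(\pi_l-\pi_l^*+O(\delta))$. This has the following consequence.

$(\ast)$ *It is impossible that, simultaneously, absorber $l$ has vector zero, the lookup players have $\sum_i r_{il}=o(1)$, and $\pi_l\le\pi_l^*-\sigma b^2$.*

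Indeed, the fillers' instructions would be negative. By (b), $\sum_ir_{il}$ would be at most $2+o(1)$, with the $2$ coming from idle players. This contradicts (a).

The second alternative in (c) would produce exactly this situation. So all firm workers obey in every coordinate. The fillers' total is at most $4$ in each coordinate, so $\pi_l\le\pi_l^*+O(\delta)$. Subtracting the contribution of writers and squarers, we get
$$\sum_{i\text{ small}}\|r_i\|_1^2=O(MKb^2)\le\eta^2 .$$

By (a), the small vectors sum to $\nu+O^*(\delta)$. Hence
$$\log J=\sum_{i\text{ small}}\big(\log A_{r_i}-\langle r_i,z\rangle\big)+O^*(\delta),\tag{1}$$
where the error is linear in $z$. It follows that $\|J(z/2\eta)\|=O(1)$. So $J$ is short at level $1$, and $J(z^j)=1+O(\eta)$. Also $|x_j|=O^*(1)\le\delta^{-1/20}$.

#### Writers and squarers

Every writer sees $\tilde Q_i=J+O^*(\delta)$. Expanding the product $Z_1$ to first order gives
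$$Z_1=1+\delta u^{3D_1}V+F'+O^*(\delta^2),$$
where $V(z^j)=x_j$ and $F'$ is invisible at level $1$. Also $Z_2=1+O^*(\delta^2)$.

Put $\tilde Q=JZ_1Z_2$ and $v_{gj}=(x_j+g)J(z^j)$. For $G=A_a$ or $G=u$, the series $GJ$ is short at level $1$, and Lemma 3.5 gives
$$\mathcal R_{gj}(G\tilde Q)=G(z^j)\,v_{gj}+O^*(\delta).\tag{2}$$

Consider a pair of squarers with home $a$, displaced by $\xi_\pm$ in the first coordinate. Each sees the whole product except her own displacement, so
$$A_a\tilde Q_i=\tilde Q\,\frac{A_a^2}{A_a+\xi_\pm u}=\tilde Q\,(A_a-\xi_\pm u)+O(\xi_\pm^2).$$
Therefore
$$\xi_\pm=\pm\delta^3\sqrt{\omega_a}\,\big(v-\xi_\pm v'+O^*(\xi_\pm^2/\delta)\big),$$
where $v=\mathcal R_{gj}(A_a\tilde Q)/A_a(z^j)$ and $v'=\mathcal R_{gj}(u\tilde Q)/A_a(z^j)$. These two numbers are *the same for both players*. By (2),
$$v=v_{gj}+O^*(\delta),\qquad v'=\psi_a(z^j)v_{gj}+O^*(\delta).$$

Starting from $\xi_\pm=O^*(\delta^2)$, we obtain first $\xi_\pm=O^*(\delta^3)$, and then
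$$\xi_\pm=\pm\delta^3\sqrt{\omega_a}\,v-\delta^6\omega_avv'+O^*(\delta^8).$$
The first-order terms cancel in the pair's factor of $Z_2$:
$$(1+\xi_+\psi_a)(1+\xi_-\psi_a)=1+\delta^6v_{gj}^2\,\omega_a\Psi_{aj}+O^*(\delta^7).$$
Multiplying over all pairs and using Lemma 3.6, we get
$$Z_2=1+\delta^6\Big(\sum_{g=1}^3u^{3gD_2}V_g+\Sigma\Big)+O^*(\delta^7).\tag{3}$$
Here $V_g$ has degree at most $dm$, $V_g(z^j)=v_{gj}^2$, and $\Sigma$ is a boundary series.

#### Lookup players

Expand each $\psi_a$ in $\Sigma$ in powers of $z'$. The terms of degree $k$ in $z'$ have denominator $1$ or $(1+\sigma u)^{k+1}$. So $W\Sigma$ is a polynomial of degree at most $D_2+2$ in $u$, plus a series invisible at level $2$.

A lookup player sees $\tilde Q_i=G_iZ_2$, where $G_i=JZ_1/A_{r_i}$. The writers' homes lie in $[0,\sigma^c]^d$ and their displacements are $O^*(\delta)$, so $\|Z_1(z/2d\sigma^c)\|=O(1)$. Thus $G_i$ is short at level $2$, and $G_i(z^j)=1+O(\eta)$. Lemma 3.5 and (3) give
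$$\frac{R^2_{gj}(W\tilde Q_i)}{\delta^6W(z^j)}=\Lambda_i\,(x_j+g)^2+O^*(\delta),\qquad \Lambda_i=J(z^j)^2G_i(z^j)=1+O(\eta).$$
The factor $\Lambda_i$ does not depend on $g$. So, with $\tau=(x_j-t)/w$, her instruction is
$$\big(1+\sigma^3f_j(t)-\Lambda_i\tau^2+O(\delta^{1/2})\big)\,b_j .$$
This is negative if $|\tau|>2$. If $|\tau|\le2$, then $f_j(t)=\phi_j+O(\sigma)$ by the choice of $w$, and its positive part is
$$\big((1+\sigma^3\phi_j-\tau^2)_++O(\sigma^4)\big)\,b_j .\tag{4}$$
Since $|x_j|\le\delta^{-1/20}$, the values of $\tau$ in $[-2,2]$ form a full grid of spacing $1/K$.

We use the midpoint rule in the following form. If $\varphi$ has compact support and a Lipschitz derivative, then
$$\Big|\sum_{k\in\mathbb Z}\varphi(\tau_0+k/K)-K\int\varphi\Big|\le\frac1K\int|\varphi''|.\tag{5}$$
By (4) and (5), the squares of the positive parts of the lookup instructions in coordinate $l$ sum to the middle term of $\pi_l^*$, up to $O(M\sigma b^2)$. The positive parts themselves sum to $O(MKb)=o(1)$.

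If absorber $l$ had vector zero, (b) would therefore put us in the situation excluded by $(\ast)$. By (d), then, *all workers obey*. Moreover, $\pi_l\le\pi_l^*+O(\delta)$ shows that each absorber has
$$\|r_i\|_1^2\le2mM\sigma b^2.\tag{6}$$
In particular, all small vectors lie in $[0,b]^d$.

#### Putting Everything Together

Let $X=\log(J/J_0)$ and $|h|\le1$. By (1) and Lemma 3.7(ii),
$$[X,h]=K\sum_jI_j(h,1)-\sum_{i\text{ small}}\hat h(r_i)+O^*(\delta).$$
The polynomial $\hat h$ and its gradient vanish at $0$. So fillers, idle players and lookup players with $|\tau|>2$ contribute $O^*(\delta)$ to the sum. For the same reason, (5) applies to $\tau\mapsto\hat h((t-\tau^2)_+b_j)$.

By (4) and (5), the remaining lookup players for $j$ contribute
$$K\,I_j(h,1+\sigma^3\phi_j)+O(m^{O(1)}\sigma^2)=K\,I_j(h,1)+\sigma\phi_j\,\partial_tI_j(h,1)+O(m^{O(1)}\sigma^2).$$
Consequently
$$[X,h]=-\sigma\sum_j\phi_j\,\partial_tI_j(h,1)-\sum_{i\text{ absorber}}\hat h(r_i)+O(m^{O(1)}\sigma^2).\tag{7}$$

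By (6) and (7), $\|X\|_*\le m^{O(1)}\sigma$. Lemma 3.7(i) then gives $\|e^X-1-X\|_*\le m^{O(1)}\sigma^2$.

Now apply (7) to $h^j/|h^j|$. This polynomial has no terms of degree below three, so $[1,h^j]=0$, and by (6) the absorbers contribute at most $m^{O(1)}\sigma^{3/2}$. Lemma 3.7(iii) yields
$$y_j(J)=\sigma^{-1}[e^X,h^j]=\phi_j+O(m^{O(1)}\sigma^{1/2}).$$
The exponents $O(1)$ depend only on $d$, so for large $c$ the error is below $1/20$. Since $\phi_j=f_j(\lambda_j(y(J)))$, the vector $y(J)$ solves the network, and so does any sufficiently close rational approximation to it. Such an approximation can be computed from the $r_i$ in polynomial time. ∎

## 4 Open Problems

What happens between error $1/n$ and error $n^{-1+\Omega(1)}$? For well-supported equilibria, Corollary 3.2 covers every inverse polynomial error. For ordinary $\epsilon$-equilibria, the idle players can add noise of mean $n\epsilon$. When this is large it hides the event $T_l<0$ on which Lemma 3.3 relies, and we have not determined the complexity in that window.

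Can the power of $\log\log n$ in the exponent be identified? This would need a sharper form of ETH for PPAD, as well as a more economical version of Theorem 2.2.

## Appendix: Missing Proofs

**Proof of Lemma 2.3:** We first make the circuits shallow, following the idea of LOCAL-END-OF-A-LINE in [Rub16]. Draw an edge $v\to v'$ when $v\ne v'$, $S(v)=v'$ and $P(v')=v$. We may assume that $0$ has an outgoing edge, since otherwise it is a solution. Any other vertex whose indegree and outdegree differ is a solution.

Take a circuit with $g=O(N)$ wires that computes $S(v)$, $P(v)$ and flags for the two possible edges at $v$. Let $\tau(v)$ list its wire values in topological order, inputs first. Replace each edge $v\to v'$ by the path through the states
$$\big(\tau(v),\ \tau(v')_{\le k}\,\tau(v)_{>k},\ k\big)\qquad(0\le k\le g),$$
$$\big(\tau(v)_{\le2g-k}\,\tau(v')_{>2g-k},\ \tau(v'),\ k\big)\qquad(g\le k\le2g),$$
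with the counter taken modulo $2g$. All other strings are isolated. A state with nonzero counter determines its edge, so the ends of paths are the states $(\tau(v),\tau(v),0)$ for the original ends $v$.

A string is a state of the first kind exactly when all of the following hold:

- its first list is consistent at every gate and has the outgoing flag set;
- the two lists agree after position $k$;
- each of the first $k$ bits of the second list is correct.

Here an input bit is correct if it matches $S(v)$ as recorded in the first list, and a gate bit is correct if it is consistent with the earlier bits of the second list. A step forward writes the next correct bit, and a step back copies a bit from the first list. States of the second kind are treated symmetrically.

Each condition involves $O(1)$ bits and the counter. So the new successor and predecessor, which fix a string having no such neighbour, have circuits of size $\tilde O(N)$ and depth $\tilde O(1)$. Adding a fixed string modulo two moves the source to $0$.

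Now make these circuits layered, with fan-out two, depth $\tilde O(1)$, and width a power of two that is $\tilde O(N)$ and at least $L$. Each layer can be written as a permutation of the bits followed by maps on consecutive pairs of bits. By [Ben64], any permutation of $2^k$ positions is a product of $2k-1$ stages, each of which swaps some pairs of positions differing in one fixed binary digit. Cut the positions into consecutive words of length $L$. In every stage, each output word depends on at most two input words, so the stage needs $\tilde O(N/L)$ word gates. ∎

**Proof of Lemma 3.6:** Fix the last $d-1$ coordinates of $a$ and let $a_1=t$ vary. Write $\psi(t)$, $\Psi(t)$ and $A(t)=A_a(z^j)=1+O(\sigma)$ for the resulting functions. Since $\psi'=-\psi^2$ and $A'/A=\psi(t)(z^j)$, we have $(\psi/A^2)'=\Psi/A^2$.

Every coefficient of the truncated series $A(t)\Psi(t)$ is a polynomial in $t$ of degree less than $D$. Let $t_1,\dots,t_D$ be the Chebyshev nodes of $[0,\sigma]$, with Lagrange polynomials $L_k$. Then, for $0\le t\le\sigma$,
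$$\frac{\psi(t)}{A(t)^2}-\frac{\psi(0)}{A(0)^2}=\sum_k\Big(A(t_k)\int_0^tL_kA^{-3}\Big)\Psi(t_k).\tag{8}$$

Substitute $t=\sigma(1+\cos\vartheta)/2$, so that the nodes correspond to $\vartheta_k=(2k-1)\pi/2D$. Then
$$L_k=\frac1D\Big(1+2\sum_{i=1}^{D-1}\cos i\vartheta_k\,\cos i\vartheta\Big).$$
Hence $|L_k|\le2$, and Fejér's quadrature weights satisfy
$$\int_0^\sigma L_k=\frac\sigma D\Big(1-2\sum_{1\le i<D/2}\frac{\cos2i\vartheta_k}{4i^2-1}\Big)\ge\frac\sigma{D^2}.$$
As $A^{-3}=1+O(\sigma)$, all coefficients in (8) for $t=\sigma$ are at least $\sigma/2D^2$. For this $t$, the left side of (8) is a boundary series.

By Lemma 3.4(ii) with $\lambda=\sigma$ and $k=D$, the series $F$ is a combination, with coefficients $O^*(1)$, of series $\psi_a$ with $a$ in a grid. By (8), it is therefore a signed combination of the $\Psi(t_k)$ on the $D^{d-1}$ grid lines, plus a boundary series. On each line, adding an $O^*(1)$ multiple of (8) with $t=\sigma$ makes all the weights nonnegative. ∎

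**Proof of Lemma 3.7:** We use A. A. Markov's inequality: a polynomial $p$ of degree $k$ satisfies $\max_{[0,1]}|p'|\le2k^2\max_{[0,1]}|p|$. In particular, $Eh(r)=\frac d{d\tau}h(\tau r)\big|_{\tau=1}=\sum_kkh_k(r)$ has $|Eh|\le m^{O(1)}|h|$.

(i) Modulo terms of degree above $dm+3$, the unit ball of $\|\cdot\|_*$ is the convex hull of the series $\pm1/A_r$ with $r\in[0,b]^d$. So it suffices to treat these. We have
$$\frac1{A_rA_{r'}}=\int_0^1A_{(1-t)r+tr'}^{-2}\,dt,\qquad A_r^{-2}=\frac d{d\tau}\,\frac\tau{A_{\tau r}}\Big|_{\tau=1}.$$
The second identity gives $[A_r^{-2},h]=h(r)+Eh(r)$, and the bound follows.

(ii) The pairing of $(-\langle r,z\rangle)^k$ with $h$ is $h_k(r)$, which gives the identity. The bounds follow from Markov's inequality, from $\nabla^2\hat h(r)=\int_0^1\tau\,(\nabla^2h)(\tau r)\,d\tau$, and from the vanishing of $\hat h$ and its gradient at $0$.

(iii) Let $q$ be $(r_1/b_{j1})^3$ times the tensor Lagrange polynomial of the node $b_j$. Then $q(b_{j'})=\mathbf 1[j=j']$, $|q|\le m^{O(1)}$, and $q$ has no terms of degree below three. With $\beta_k=\int_{-1}^1(1-\tau^2)^kd\tau$, a change of variable gives
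$$I_{j'}(h,t)=\sum_{k\ge2}\frac{h_k(b_{j'})}k\,\beta_k\,t^{k+1/2}.$$
So $h^j=-\sum_k kq_k/((k+\frac12)\beta_k)$ has the required derivatives.

The beta integral gives
$$\frac1{(k+\frac12)\beta_k}=\frac1\pi\int_0^1\frac{\tau^k\,d\tau}{\sqrt{\tau(1-\tau)}} .$$
Thus $-h^j(r)$ is an average of the values $Eq(\tau r)$, and $|h^j|\le m^{O(1)}$. By interpolation, the coefficients of $h^j$ are at most $(m/b)^{O(m)}=O^*(1)$, which bounds the functional. ∎
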